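\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sgn}{sgn}

\title[Frame-Indifferent Multi-Well Problems in Three Dimensions]{On the Sharp Sobolev Threshold and the Energy Scaling of Frame-Indifferent Multi-Well Problems in Three Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

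\begin{document}

\begin{abstract}
In a range of multi-well models with no or only linearized frame indifference, the order of lamination of the boundary datum governs the scaling of the singularly perturbed energy. We show that the geometrically nonlinear theory behaves differently. Let $K$ be a finite union of $SO(3)$-invariant wells of equal determinant which contains three pairwise twin-related wells with linearly independent axes. For a relatively open set of affine boundary data we construct exact solutions of $\nabla u\in K$ with $\nabla u\in W^{s,p}$ whenever $sp<1$. This range is sharp, and the minimal energy is $\epsilon^{1-o(1)}$. The results apply, with boundary data near the undistorted parent lattice, to the cubic-to-tetragonal, trigonal, orthorhombic (CuAlNi) and monoclinic (NiTi) transformations. No smallness of the transformation strain is assumed.
\end{abstract}

\maketitle
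\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the geometrically nonlinear theory of martensite \cite{BJ92,Bha03}, microstructures are deformations whose gradients lie in or near a set of wells
\begin{equation}\label{eq:K}
K=\bigcup_{i}SO(3)U_i\subset\Sigma:=\{F\in\R^{3\times3}:\det F=D\},
\end{equation}
with finitely many symmetric positive definite matrices $U_i$. In this article we ask how regular such a microstructure can be, and how much surface energy it requires. For a bounded Lipschitz domain $\Omega\subset\R^3$ and $F\in\Sigma$ we consider the differential inclusion
\begin{equation}\label{eq:incl}
\nabla u\in K\ \text{ a.e. in }\Omega,\qquad u(x)=Fx\ \text{ on }\p\Omega,
\end{equation}
and, for $p\in[1,\infty)$, the singularly perturbed energy
\begin{equation}\label{eq:energy}
E^{(p)}_\epsilon(F):=\inf\Big\{\int_\Omega\dist^p(\nabla u,K)\,dx+\epsilon|D^2u|(\Omega):\ u\in Fx+W^{1,p}_0(\Omega;\R^3)\Big\}.
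\end{equation}

The two problems are linked, since lower bounds for \eqref{eq:energy} limit the regularity of solutions of \eqref{eq:incl} \cite{RTZ19}. Scaling laws might therefore separate regular microstructures from the wild ones produced by convex integration. With this motivation, R\"uland and Tribuzio \cite{RT21} studied model wells without frame indifference and proved, for $p=2$, that boundary data of lamination order $m$ cost $\epsilon^{2/(m+2)}$. They later obtained the lower bound $\epsilon^{1/2}$ for second order data in the geometrically linearized cubic-to-tetragonal transformation \cite{RT23}. For its nonlinear counterpart, \eqref{eq:incl} has Lipschitz solutions for an open set of data \cite{CDK07}, whereas solutions with $\nabla u\in BV$ are locally simple laminates \cite{Kir98}. This leaves open where the transition occurs, and what happens for the transformations of lower symmetry found in the common shape-memory alloys. Here we
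\begin{itemize}
\item identify $sp=1$ as the threshold for solutions of \eqref{eq:incl} with $\nabla u\in W^{s,p}$, under a simple algebraic condition on three of the wells;
\item deduce that the energy \eqref{eq:energy} has scaling exponent one for an open set of data, whatever their order of lamination;
\item verify the condition for all transformations with a cubic parent phase outside two explicit exceptional families.
\end{itemize}

\subsection{Twinning triangles and the Sobolev threshold}

Two distinct wells of equal determinant are rank-one connected exactly when $U_i^2-U_j^2$ has a kernel. This kernel, the \emph{axis} of the pair, is the line common to its two twinning planes.

\begin{defi}
Three distinct wells $SO(3)U_i\subset\Sigma$, $i=1,2,3$, form a \emph{twinning triangle} if there is a basis $v_1,v_2,v_3$ of $\R^3$ with $U_i^2v_k=U_j^2v_k$ whenever $\{i,j,k\}=\{1,2,3\}$.
\end{defi}

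Equivalently, $U_i^2=G+\kappa\,n_i\otimes n_i$ with a symmetric matrix $G$, a number $\kappa\neq0$ and a basis $n_1,n_2,n_3$ (see Section \ref{sec:normal}). We associate with such wells the set
\[
\mathcal T:=\Big\{F\in\Sigma:\ F^TF=G+\kappa\sum_{i=1}^3\sigma_i\,n_i\otimes n_i\ \text{ with }\sigma_1,\sigma_2,\sigma_3>0\Big\}.
\]
For the tetragonal wells it is the nonlinear analogue of the triangle of second order data in \cite{RT23}. Our lower bounds use the following condition.
\begin{itemize}
\item[(N)] $\p\Omega$ is of class $C^1$ near some point whose normal $\nu$ satisfies $F+a\otimes\nu\notin K$ for all $a\in\R^3$.
\end{itemize}
A nonzero quadratic form vanishes on at most two planes. Hence (N) holds for every $F\in\Sigma\setminus K$ if $\Omega$ is a $C^1$ domain. It also holds for every polyhedron if $F\notin K$ has no rank-one connection to $K$.

\begin{thm}[The Sobolev threshold]\label{thm:threshold}
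Let $K$ be as in \eqref{eq:K} and contain a twinning triangle. Then there is a relatively open, lamination convex set $\mathcal F\subset\Sigma$ with $\mathcal T\subset\mathcal F$ such that the following holds for all $F\in\mathcal F$, all bounded Lipschitz domains $\Omega$, and all $s\in(0,1)$, $p\in[1,\infty)$.
\begin{itemize}
\item[(i)] If $sp<1$, then \eqref{eq:incl} has a Lipschitz solution with $\nabla u\in W^{s,p}(\Omega)$.
\item[(ii)] If $sp\geq1$ and \emph{(N)} holds, then it has no such solution.
\end{itemize}
\end{thm}

The substance of the theorem is (i). Part (ii) is an elementary boundary effect.

\subsection{The energy scaling}

\begin{thm}[Scaling of the multi-well problem]\label{thm:energy}
Let $K$, $F\in\mathcal F$ and $\Omega$ be as in Theorem \ref{thm:threshold}, assume \emph{(N)}, and let $p\in[1,\infty)$. Then there are $c,\epsilon_0>0$, and for every $s\in(0,1)$ a constant $C_s$, such that
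\[
c\,\epsilon|\log\epsilon|\leq E^{(p)}_\epsilon(F)\leq C_s\,\epsilon^s\qquad\text{for all }\epsilon\in(0,\epsilon_0).
\]
\end{thm}

Thus the hierarchy of exponents in \cite{RT21} does not persist under full frame indifference. As $\epsilon\to0$, regularized convex integration solutions are cheaper even than the scale $\epsilon^{2/3}$ of branched simple laminates \cite{KM94}. The statement is asymptotic: our constants are very large, and we say nothing about the values of $\epsilon$ at which this regime begins.

\subsection{Transformations with a cubic parent phase}

Let $\mathcal P\subset SO(3)$ be the rotation group of the cube.

\begin{thm}[Cubic austenite]\label{thm:cubic}
Let $K=\bigcup_{R\in\mathcal P}SO(3)RUR^T$ and $\mathsf C=U^2$. Assume that one of the following holds:
\begin{itemize}
\item[(a)] $\mathsf C$ is diagonal with exactly two distinct eigenvalues;
\item[(b)] $\mathsf C_{12}\mathsf C_{13}\mathsf C_{23}\neq0$;
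\item[(c)] $\mathsf C$ is not diagonal, and its diagonal entries are not all equal.
\end{itemize}
Then Theorems \ref{thm:threshold} and \ref{thm:energy} apply, and $\mathcal F$ contains a neighbourhood of $D^{1/3}\Id$ in $\Sigma$.
\end{thm}

Case (a) is the tetragonal transformation. Case (b) contains the trigonal transformation and the monoclinic one of NiTi. Case (c) contains the orthorhombic transformation of CuAlNi and the monoclinic one of CuZnAl; see \cite{Bha03} for the matrices. We do not cover diagonal $\mathsf C$ with three distinct entries, nor $\mathsf C$ with constant diagonal and a vanishing off-diagonal entry. We also do not determine whether $\mathcal F$ is the whole relative interior of the lamination convex hull, or the exact correction to the rate $\epsilon$.

\subsection{Structure of the construction}

We measure a piecewise affine map by the integral of $r^{-s}$, where $r$ is the distance to its interfaces. The main step takes a unit cell whose gradient is at distance $t$ from a well, and replaces it by cells for which this integral, weighted by a small power of the distance to $K$, is smaller.

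To do so we superpose $J$ families of thin needles of period $\rho$, cut off on nested sets. Between the needles the distance to the well then decays exponentially in $J$, while the boundary layer contributes only $J^2\rho^{1-s}$. This is where every $s<1$ becomes accessible. Two difficulties remain.

First, the states which we can use form a cusp at each well: one strain component has to be controlled up to $o(t^2)$, while the others are of size $t$. We respect this constraint by writing the cut-off in terms of a cubic spline potential.

Secondly, the needles must themselves be resolved efficiently. This is done by descending in dimension. A needle lies close to a two-well face of the hull and is long enough to carry an essentially planar construction. The needles of the planar construction lie close to an edge and carry simple laminates. Crossings of needles are more expensive, but are thin in two directions.

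\subsection{Relation to the literature}

Convex integration under a determinant constraint is due to M\"uller and \v Sver\'ak \cite{MS99}, and explicit piecewise affine cut-offs were found by Conti and Theil \cite{CT05}. Dolzmann and Kirchheim \cite{DK03} showed that the hull of the tetragonal wells has interior points. Conti, Dolzmann and Kirchheim \cite{CDK07} obtained Lipschitz solutions despite the degenerate shape of this hull at the wells. From these two articles we take the idea of moving through the hull along two-well hulls, whose description goes back to \cite{BJ92}.

Solutions with $\nabla u\in W^{s,p}$ for $sp$ below some positive, non-optimized exponent were constructed for several models by R\"uland, Zillinger and Zwicknagl \cite{RZZ18}, and for the planar nonlinear two-well problem by Della Porta and R\"uland \cite{DPR20}. Chan and Conti \cite{CC15} derived frame-indifferent scaling laws for data on the boundary of the planar hull. It was suggested in \cite{DPR20} that interior data are probably no cheaper than these. Theorem \ref{thm:energy} shows that in three dimensions interior data reach the largest possible exponent. For higher order laminates in linearized or gauge-free models we refer to \cite{KKO13,RT21,RT23,MR25,HMR26}.

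Refinement towards the boundary originates in \cite{KM94}, and needles of small volume fraction appear in \cite{Con06}. Logarithmic lower bounds caused by an incompatible boundary were obtained in \cite{GRTZ24}; we include a short proof for our setting.

\subsection{Outline of the article}
\begin{itemize}
\item Section \ref{sec:not} sets up the bookkeeping for piecewise affine maps.
\item Section \ref{sec:needles} constructs needle laminates and their superpositions.
\item Section \ref{sec:planar} proves the planar result used inside the needles.
\item Section \ref{sec:geometry} describes twinning triangles and lifts the planar result to three dimensions.
\item Sections \ref{sec:wells}--\ref{sec:cubic} prove Theorems \ref{thm:threshold}--\ref{thm:cubic}.
\end{itemize}

\section{Notation and Auxiliary Results}\label{sec:not}

Until the end of Section \ref{sec:wells} we fix $s\in(0,1)$ and set $\beta:=(1-s)/3$. Constants may depend on $s$ and on the wells; further dependences are indicated. We write $Q=(0,1)^d$ with $d\in\{2,3\}$.

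A Lipschitz map $u$ on a bounded open set is \emph{piecewise affine} if the open set $\mathcal R(u)$ on which it is locally affine has full measure. A \emph{frame} is an invertible matrix $\Lambda$. Let $\dist^\Lambda$ be the distance for the norm $|\Lambda^{-1}\cdot|$, and put
\[
r_u^\Lambda(x):=\dist^\Lambda(x,\R^d\setminus\mathcal R(u)),\qquad r_u:=r_u^{\Id},\qquad\text{so that}\quad r_u^{\Lambda'}\geq r_u^\Lambda/|\Lambda^{-1}\Lambda'|.
\]

\begin{defi}
An \emph{$X$-construction in the frame $\Lambda$} is a piecewise affine map $w$ on $\Lambda Q$ with $w(x)=Xx$ on the boundary and $\det\nabla w=\det X$ a.e. Its \emph{content} is $\fint_{\Lambda Q}r_w^{-s}$. If no frame is mentioned, then $\Lambda=\Id$.
\end{defi}

We use three elementary facts.

\emph{Thin convex sets.} Let $V$ be convex with $\diam V\leq h$, and contained in $k\in\{1,2\}$ uniformly transversal slabs of width $Cth$, where $t\le1$. The coarea formula and the monotonicity of the perimeter of convex sets give
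\begin{equation}\label{eq:thin}
\int_V\dist(x,\p V)^{-s}\leq Ct^{k-s}h^{d-s}.
\end{equation}
Suppose that $V$ lies in one such slab, whose unit normal satisfies $|\nu\cdot e_i|\leq Ct$, and let $\Lambda$ be the diagonal frame which stretches $e_i$ by a factor comparable to $1/t$. Then $\Lambda^{-1}V$ lies in two transversal slabs of width $Cth$, so that
\begin{equation}\label{eq:thin2}
\int_V\dist^\Lambda(x,\p V)^{-s}\leq Ct^{1-s}h^{d-s}.
\end{equation}

\emph{Compositions.} Let $\Phi_i$ be piecewise affine, volume-preserving bi-Lipschitz maps of $Q$ onto itself. If all $\Psi_i=\Phi_i\circ\dots\circ\Phi_1$ are $C$-Lipschitz, then
\begin{equation}\label{eq:comp}
r_{\Psi_J}^{-s}\leq C\sum_{i=1}^Jr_{\Phi_i}^{-s}\circ\Psi_{i-1}.
\end{equation}

\emph{Insertion.} Let a map be affine with gradient $X$ on a bounded open set $U$, and let $w$ be an $X$-construction in the frame $\Lambda$. Decompose $\Lambda^{-1}U$ into Whitney cubes, and place a translated and rescaled copy of $w$ on the image of each cube. For every $f\geq0$ and every assignment of frames $\Lambda'(\cdot)$, the new map $u$ satisfies
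\begin{equation}\label{eq:insert}
\int_U\big(r_u^{\Lambda'(\nabla u)}\big)^{-s}f(\nabla u)\leq C_0\int_U\dist^\Lambda(x,\p U)^{-s}\ \fint_{\Lambda Q}\big(r_w^{\Lambda'(\nabla w)}\big)^{-s}f(\nabla w),
\end{equation}
where $C_0\geq1$ is an absolute constant. In particular, $w$ yields a construction in any other frame $\tilde\Lambda$, with content larger by at most a factor $C|\tilde\Lambda^{-1}\Lambda|^s$.

\begin{lem}[Iteration]\label{lem:iter}
Let $\mathcal Z,\mathcal A_0,\mathcal A_1,\dots$ be subsets of a bounded set of matrices, with $\mathcal Z\cap\mathcal A_k=\emptyset$. Let $\Lambda_k(X)$, $X\in\mathcal A_k$, be frames with uniformly bounded inverses, and let $W$ be a function on $\bigcup\mathcal A_k$ with positive infimum. Suppose that for every $X\in\mathcal A_k$ there is an $X$-construction $w$ in the frame $\Lambda_k(X)$ with $\nabla w\in\mathcal A_{k+1}\cup\mathcal Z$ and
\[
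\fint\mathbf 1_{\mathcal A_{k+1}}(\nabla w)\big(r_w^{\Lambda_{k+1}(\nabla w)}\big)^{-s}W(\nabla w)\leq\frac{W(X)}{2C_0},\qquad\fint\mathbf 1_{\mathcal Z}(\nabla w)\,r_w^{-s}\leq AW(X).
\]
Then for every $X\in\mathcal A_0$ there is an $X$-construction in the frame $\Lambda_0(X)$ with gradient in $\mathcal Z$ and content at most $2AW(X)$.
\end{lem}

\begin{proof}
Insert repeatedly wherever the gradient is not in $\mathcal Z$. By \eqref{eq:insert}, the weighted mean over the unfinished part after $k$ steps is at most $2^{-k}W(X)/C_0$. Its integrand is bounded below, so the measure of that part tends to zero. The maps are uniformly Lipschitz and thus converge to a construction with gradient in $\mathcal Z$. Step $k+1$ adds at most $2^{-k}AW(X)$ to the content.
\end{proof}

We pass from two to three dimensions by coning, as in Alexander's trick.

\begin{lem}[Coning]\label{lem:cone}
Let $w$ be a planar $\Id$-construction, $N\geq4$ and $a(z)=\min\{1,Nz,N(1-z)\}$. On $(0,1)^2\times(0,1)$ set $\Psi(y,z)=(a(z)w(y'),z)$ if $y':=y/a(z)\in(0,1)^2$, and $\Psi(y,z)=(y,z)$ otherwise. Then $\Psi$ is an $\Id$-construction, and in the first case
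\[
\nabla\Psi=\begin{pmatrix}Z&\xi\\0&1\end{pmatrix},\qquad Z=\nabla w(y'),\qquad|\xi|\leq2N\big(|w(y')-y'|+|Z-\Id|\big).
\]
In the \emph{middle part} $\{a=1\}$ we have $\xi=0$. Call the rest the \emph{ends}, and put $Z=\Id$ in the second case. For $f\geq0$ and $\mathcal I=\int r_w^{-s}f(\nabla w)$,
\[
\int_{\rm middle}r_\Psi^{-s}f(Z)\leq C\mathcal I,\qquad\int_{\rm ends}\big(r_\Psi^{\diag(1,1,1/N)}\big)^{-s}f(Z)\leq\frac CN\big(\mathcal I+f(\Id)\big).
\]
\end{lem}

\begin{proof}
Where $w(y)=Zy+c$, we have $\Psi=(Zy+a(z)c,z)$. This gives the gradient. In the middle part, $r_\Psi\geq\min\{r_w(y),\dist(z,\{1/N,1-1/N\})\}$. At each end use the coordinates $(y,a)\in(0,1)^3$. Inside the cone the distance to the interfaces is at least $c\min\{a\,r_w(y/a),1-a\}$, and the complement of the cone is a fixed polyhedron. Now integrate.
\end{proof}

\section{Needle Laminates and Cascades}\label{sec:needles}

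Fix a linear form $\ell$ on $\R^{d\times d}$. A \emph{shear} is a matrix $N=b\otimes n$ with orthonormal vectors $b,n$. We call it \emph{admissible} if there is a homogeneous second order operator $\mathcal B$ with constant coefficients, mapping functions to vector fields, such that for all $\phi$ and $f$
\begin{equation}\label{eq:potential}
\dive\mathcal B\phi=0,\qquad\ell(\nabla\mathcal B\phi)=0,\qquad\mathcal B[f(x\cdot n)]=f''(x\cdot n)\,b.
\end{equation}
In particular $\ell(N)=0$. The constants in this section depend on bounds for $\ell$ and for the coefficients of $\mathcal B$. In the plane we take $\ell=0$; then every shear is admissible, with $\mathcal B=b\,\p_n^2-n\,\p_b\p_n$.

\subsection{A single family of needles}

The first lemma corrects Jacobians. It uses the subdivision at incentres familiar from \cite{WF87}.

\begin{lem}\label{lem:volume}
Consider a locally finite triangulation of a polyhedral subset of $\R^d$ by simplices of diameter at most $C$ and inradius at least $1/C$. To each simplex $T$ and each of its facets $f$ assign a flux $j_{T,f}$ with $|j_{T,f}|\leq\epsilon$. Assume that $j_{T,f}=-j_{T',f}$ if $f=T\cap T'$, and that the fluxes vanish on boundary facets. If $\epsilon$ is small, there is a homeomorphism $\Xi$ of the set, affine on boundedly many convex pieces of each simplex, with
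\[
\det\nabla\Xi=1+|T|^{-1}\sum_fj_{T,f}\ \text{ on }T,\qquad|\nabla\Xi-\Id|+|\Xi-\mathrm{id}|\leq C\epsilon.
\]
It is the identity on boundary facets and on simplices all of whose fluxes vanish.
\end{lem}

\begin{proof}
Let $c_T$ be the incentre of $T$, and $T_f$ the convex hull of $c_T$ and $f$. If $f=T\cap T'$, the segment $[c_T,c_{T'}]$ meets $f$ at a point $x_f$. This point is a convex combination of the points at which the two inscribed balls touch $f$, so it stays away from the relative boundary of $f$. Triangulate $T_f\cup T'_f$ by joining $x_f$ to its boundary facets, and move $x_f$ along the segment. The induced map has constant Jacobian on $T_f$ and on $T'_f$. A displacement $O(\epsilon)$ lets $T_f$ gain the volume $j_{T,f}$. Doing so for all $f$ defines $\Xi_1$.

Let $c_T'\in T$ have the barycentric coordinate $(|T_f|+j_{T,f})/(|T|+\sum_{f'}j_{T,f'})$ at the vertex opposite to $f$. Let $\Xi_2$ fix $\p T$, send $c_T'$ to $c_T$, and be affine on the cones from $c'_T$ over the facets. Then $\Xi=\Xi_1\circ\Xi_2$ has the stated properties.
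\end{proof}

\begin{lem}[Cutting off needles]\label{lem:needle}
There are $\theta_0,L,C>0$ with the following property. Let $N=b\otimes n$ be admissible, $\theta\in[0,\theta_0]$, $\mu\in(0,\frac12]$, $\rho>0$, $z_0\in\R$, and let $U$ be bounded and open. Let $h$ be the $\rho$-periodic function of mean zero with $h'=\mathbf 1_{\mathcal S}-\theta$, where $\mathcal S=z_0+\rho((0,\theta)+\Z)$. Then there are a volume-preserving bi-Lipschitz map $\Phi$ of $\R^d$ and a function $\chi$ with values in $\{0,1\}$ such that:
\begin{itemize}
\item[(i)] $\Phi=\mathrm{id}$ outside $U$, and $|\Phi-\mathrm{id}|\leq C\theta\mu\rho$. If $\dist(x,U^c)\geq L\rho$, then $\Phi(x)=x+\mu h(x\cdot n)b$ and $\chi(x)=\mathbf 1_{\mathcal S}(x\cdot n)$.
\item[(ii)] $\chi(x)\leq\mathbf 1_U(x)\mathbf 1_{\mathcal S}(x\cdot n)$, and
\[
\nabla\Phi=(\Id+E)(\Id+\chi\mu N),\qquad|E|\leq C\theta\mu,\qquad|\ell(E)|\leq C\theta^2\mu.
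\]
\item[(iii)] Every ball of radius $\rho$ is cut by at most $C$ hyperplanes into pieces on which $\Phi$ is affine and $\chi$ is constant.
\end{itemize}
\end{lem}

\begin{proof}
We may assume $\rho=1$, $z_0=0$. Use orthonormal coordinates $x=(y,z)$ with $z=x\cdot n$, and put $\tau=\theta\mu$.

\emph{Step 1: Lifting B-splines.} Let $B$ be a cubic B-spline whose knots $k_0,\dots,k_4$ are either consecutive points of $\frac14\Z$ or the points $0,0,\frac14,\frac12,\frac34$. Choose rational points $x_i=(y_i,k_i)$ with $y_i$ in general position, and let $\Delta_4$ be the standard four-dimensional simplex. Let $\widehat B$ be the density of the push-forward of Lebesgue measure under
\[
[0,1]^{d-1}\times\Delta_4\ni(y,\lambda)\mapsto(y,0)+\sum_i\lambda_ix_i.
\]
By the Curry--Schoenberg formula \cite{CS66}, $B$ is a multiple of the push-forward of Lebesgue measure on $\Delta_4$ under $\lambda\mapsto\sum\lambda_ik_i$. After normalization we therefore have $\sum_{k\in\Z^{d-1}}\widehat B(y-k,z)=B(z)$.

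If a face of the polytope is mapped onto a $d$-dimensional set, the divergence theorem expresses each derivative of its push-forward as a combination of the push-forwards of its facets (cf.~\cite{dBH82}). By general position this applies to all faces of dimension at least $d$, with one exception. For the double knot, the $d$-dimensional face formed by $[0,1]^{d-1}$ and the first edge of $\Delta_4$ is mapped into $\{z=0\}$. Hence $\nabla^2\widehat B$ is bounded, and $\nabla^3\widehat B$ is piecewise constant apart from a possible measure on $\{z=0\}$.

So $\widehat B$ is a compactly supported piecewise cubic, of class $C^2$ in the case of simple knots. For the double knot it is $C^1$, nonnegative, supported in $\{0\leq z\leq\frac34\}$, and $C^2$ on $\{z\geq0\}$. At $z=0^+$ its Hessian is thus a nonnegative multiple of $n\otimes n$. All hyperplanes involved are rational. We can therefore fix a $\Z^d$-periodic triangulation, compatible with the planes $z\in\frac14\Z$, on whose simplices all integer translates of these lifts are cubic. We extend $B\mapsto\widehat B$ linearly.

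\emph{Step 2: Two approximate maps.} Let $B_0$ be the combination of the double-knot spline and the spline with knots $0,\frac14,\dots,1$ which equals $z^2/2$ on $[0,\frac14]$. On $(0,1)$ define
\[
g=B_0'',\qquad g_0=(1-4z)_+,\qquad g_1=(2-|8z-4|)_+,\qquad f=\tfrac12-z+\tfrac\theta2-g-\theta g_1.
\]
Since $\int g=0$ and $\int g_1=\frac12$, the periodic extension of $f$ has mean zero. It is continuous and piecewise affine with knots in $\frac14\Z$. Hence $f=\sum_{k\in\Z}B_1''(\cdot-k)$, where $B_1$ is a combination of four simple-knot splines with bounded coefficients. For $L$ much larger than the supports of the lifts, set
\[
\phi_i=\sum_{k\in\Z^d,\ \dist(k,U^c)\geq L/2}\widehat B_i(\cdot-k),\qquad i=0,1.
\]
We call $\{\dist(\cdot,U^c)\geq3L/4\}$ the \emph{inner} and $\{\dist(\cdot,U^c)\leq L/4\}$ the \emph{outer} region.

We define $\Psi_0$ on the slab $0\leq z\leq1$; the other integer slabs are treated in the same way. The function $\zeta(y)=\p_z^2\phi_0(y,0^+)\in[0,1]$ is continuous and piecewise affine. Let $\tilde g_i$ be the nodal interpolant of $\zeta(y)g_i(z)$, and put
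\[
X=x+\theta\tilde g_0\,n,\qquad v=\mathcal B\phi_0+\theta\tilde g_1\,b.
\]
On the top of the slab $X=x$ and $v=0$. On the bottom $X=x+\theta\zeta n$ and $v=\zeta b$. For small $\theta$, the map $X$ sends the slab homeomorphically onto the part above the \emph{needle} $\{0<z<\theta\zeta(y)\}$. Set
\[
\Psi_0=(X+\tau v)\circ X^{-1}\ \text{ above the needle},\qquad\Psi_0(x)=x+\mu zb\ \text{ in the needle}.
\]
This map is continuous and fixes the planes $z\in\Z$. Let $\chi$ be the indicator function of the needles, and let $\Psi_1=x+\tau\mathcal B\phi_1$.

Both maps are the identity in the outer region. In the inner region they are displacements along $b$ which depend only on $z$. As $g=1$ on the support of $g_0$, the displacement of $\Psi_0$ is $\mu z$ for $z<\theta$ and $\tau(g+\theta g_1)$ for $z>\theta$. That of $\Psi_1$ is $\tau f$. Their sum is $\mu h$.

\emph{Step 3: Correction of the volume.} On the slab let $\psi=\zeta(y)^2\big(\frac12+\int_0^z(g_0'+g_1)\big)$, which vanishes at $z=1$, and
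\[
Y=\tau\int_0^1\adj(\nabla X+r\tau\nabla v)\,v\,dr-\tau\mathcal B\phi_0-\tau\theta\,(b\,\p_n\psi-n\,\p_b\psi).
\]
Then $|Y|\leq C\tau\theta$, the normal component of $Y$ is continuous across facets, and in each simplex
\[
\dive Y=\det\nabla(X+\tau v)-\det\nabla X.
\]
In the outer region $Y=0$. In the inner region the integrand equals $(g+\theta g_0'+\theta g_1)b$, so again $Y=0$. On the top of the slab $Y\cdot n=0$. On the bottom, the first term has normal component $-\tau\theta\zeta\p_b\zeta$, the second has none, and the third cancels the first.

Apply Lemma \ref{lem:volume} to the simplices $X(T)$, with the fluxes of $Y$ out of the facets of $T$, and extend $\Xi$ by the identity to the needles. Then $\det\nabla\Xi=\det\nabla\Psi_0$, so $\Phi_0=\Psi_0\circ\Xi^{-1}$ preserves volume. The same argument on all of $\R^d$, with $X=\mathrm{id}$, $v=\mathcal B\phi_1$, $\psi=0$ and $\phi_1$ in place of $\phi_0$, turns $\Psi_1$ into a volume-preserving map $\Phi_1$. Neither correction acts on simplices within the inner or the outer region.

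In the needles $\nabla\Phi_0=\Id+\mu N$. All other values of $\nabla\Phi_0$ and $\nabla\Phi_1$ have the form $\Id+\tau\nabla\mathcal B\phi_i+O(\tau\theta)$. In particular both maps are bi-Lipschitz. By \eqref{eq:potential}, $\Phi=\Phi_1\circ\Phi_0$ satisfies (i)--(iii).
\end{proof}

\subsection{Superposition of many families}

In the next result the first $J_0$ families are present throughout the cube, refining towards its boundary. The others are switched on one after another.

\begin{prop}[Cascades]\label{prop:cascade}
Let $M$ be a large even integer, $J=M^6$, $\mu=M^{-7}$ and $1\leq J_0\leq J/2$. For $i\leq J$ let $N_i=b_i\otimes n_i$ be admissible and $\theta_i\in[0,\theta_0]$. Let $F_0$ be invertible and $F_i=F_{i-1}(\Id-\theta_i\mu N_i)$. Then there is an $F_0$-construction $u$ with $|u-F_0x|\leq C|F_0|\mu\sum\theta_i$. Moreover, $Q$ is partitioned up to a null set into convex open sets $V$, with numbers $h_V\geq\diam V$ satisfying $\sum h_V^{d-s}\leq C_M$, such that:
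\begin{itemize}
\item[(i)] On each $V$ there are constants $j\in\{J_0,\dots,J\}$, $\chi_i\in\{0,1\}$ and $E_i$ with
\[
\nabla u=F_jT_j\cdots T_1,\qquad T_i=(\Id+E_i)(\Id+\chi_i\mu N_i).
\]
At most one $E_i$ is nonzero. For this one, $i=j$ or $j=J_0$, and $|E_i|\leq C\theta_i\mu$, $|\ell(E_i)|\leq C\theta_i^2\mu$.
\item[(ii)] If $\chi_i=1$ on $V$, then $V$ lies in a slab of width $C\theta_ih_V$ with normal $(T_{i-1}\cdots T_1)^Tn_i$.
\item[(iii)] With $\eta_j:=\exp(-(j-J_0)/(2M^4))$ we have $\int_Qr_u^{-s}\eta_{j}^\beta\leq1/M$.
\end{itemize}
\end{prop}

We call $V$ a \emph{matrix piece} if all $\chi_i$ vanish on it, and a \emph{needle piece} otherwise.

\begin{proof}
\emph{Step 1: Construction.} Let $\rho=J^{-3/(1-s)}$, $A=100L$ and $\mathsf d(x)=\dist(x,Q^c)$. For integers $m\leq J-J_0$ define
\[
\rho_m=2^{m/J_0}\rho,\quad d_m=AJ_0\rho_m\quad(m\leq0),\qquad\rho_m=\rho,\quad d_m=A(J_0+m)\rho\quad(m\geq0).
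\]
Then $d_m-d_{m-1}\geq A\rho_m/2$. A level $m>-J_0$ belongs to the index $i=m+J_0$, and we set $\Omega_m=\{\mathsf d>d_m\}$. A level $m\leq-J_0$ belongs to the index $i\in\{1,\dots,J_0\}$ congruent to $m$ modulo $J_0$, and we set $\Omega_m=\{d_m<\mathsf d<d_{m+J_0}\}$.

Let $\Pi_i=F_i^{-1}F_0=\Id+O(1/M)$. For each level $m$ belonging to $i$, define $\Phi_i$ on $\Pi_{i-1}\Omega_m$ by Lemma \ref{lem:needle}, with the data $N_i,\theta_i,\mu,\rho_m$. Elsewhere let $\Phi_i$ be the identity. Put
\[
\tilde\Phi_i=\Pi_{i-1}^{-1}\circ\Phi_i\circ\Pi_{i-1},\qquad u=F_0\circ\tilde\Phi_J\circ\dots\circ\tilde\Phi_1.
\]
Since $J\mu=1/M$, all partial compositions are uniformly bi-Lipschitz. By the chain rule, $\nabla u=F_JT_J\cdots T_1$ with $T_i=(\Id+\theta_i\mu N_i)\nabla\Phi_i$. Where $\Phi_i$ is the exact laminate, $T_i=\Id+\chi_i\mu N_i$. Where it is the identity, $T_i=\Id+\theta_i\mu N_i$ and hence $F_iT_i=F_{i-1}$. In every case $T_i$ has the form and the bounds stated in (i).

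\emph{Step 2: Trajectories.} Let $\varrho(x)=\min\{\rho,\mathsf d(x)/(AJ_0)\}$. Every period used at $x$ lies in $[\varrho(x)/2,\varrho(x)]$. So the successive images of $x$ stay within $C\varrho(x)/M$ of $x$. The map $\tilde\Phi_i$ is an exact laminate or the identity outside the zones $\{|\mathsf d-d_m|\leq2L\rho_m\}$, where $m$ belongs to $i$. For $i\leq J_0$ it is an exact laminate outside these zones. By the spacing of the $d_m$, the images of $x$ meet at most one zone and stay on one side of every other. This proves (i), with $j=J$ on $\{\mathsf d>2AJ\rho\}$.

Cover $Q$ by non-overlapping dyadic cubes of diameter $h$ comparable to $\varrho$. By Lemma \ref{lem:needle}(iii) and induction, each splits into at most $C_M$ convex sets $V$ on which all factors are affine and all $\chi_i$ are constant. Put $h_V=h$. If $\chi_i=1$, the image of $V$ under an affine map with gradient $T_{i-1}\cdots T_1$ lies in one needle of $\Phi_i$. This proves (ii).

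\emph{Step 3: Content.} We have $\int_Q\varrho^{-s}\leq C\rho^{-s}$, which gives $\sum h_V^{d-s}\leq C_M$, and $\int_{\{\mathsf d<3AJ\rho\}}\varrho^{-s}\leq CJ\rho^{1-s}$. By Lemma \ref{lem:needle}(iii), the mean of $r_{\tilde\Phi_i}^{-s}$ on each of the cubes is at most $C\varrho^{-s}$. Now \eqref{eq:comp} and the preservation of volume give
\[
\int_Qr_u^{-s}\eta_j^\beta\leq CJ^2\rho^{1-s}+CJ\rho^{-s}e^{-\beta M^2/4}.
\]
The first term equals $CM^{-6}$, and $J\rho^{-s}$ is a fixed power of $M$. This proves (iii).
\end{proof}

\section{The Planar Building Block}\label{sec:planar}

Let $(l_1,l_2,d_0)$ range over a compact subset of $\{l_1,l_2>0,\ 0<d_0<l_1l_2\}$. All constants are uniform on this subset. Define
\[
g_i(X)=l_i^2-|Xe_i|^2,\qquad\tau=\min\{g_1,g_2\},\qquad\mathcal H=\{X\in\R^{2\times2}:\det X=d_0,\ \tau(X)>0\}.
\]
This is the interior of the hull of the two wells $\{g_1=g_2=0\}$, see \cite{BJ92}. We call $X\in\mathcal H$ \emph{$\delta$-balanced} if $|\log(g_1/g_2)|\leq\delta$, and \emph{balanced} if $\frac12\leq g_1/g_2\leq2$.

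\begin{prop}\label{prop:planar}
For $\gamma,\delta\in(0,\frac12)$ there are $\eta,t_*>0$ with the following property. Let $0<t\leq t_*$, and let $X\in\mathcal H$ either satisfy $\tau(X)\geq\gamma$, or be balanced with $\tau(X)\geq4t$. Then there is an $X$-construction $w$ such that, with $\tau_w=\tau(\nabla w)$:
\begin{itemize}
\item[(i)] Almost everywhere, $\nabla w$ is $\delta$-balanced, $\tau_w\leq\delta$, and either $\tau_w\geq5t$ or $|\log(\tau_w/t)|\leq\delta$.
\item[(ii)] $|\nabla w-X|+|w-Xx|\leq\tau_w/\eta$ almost everywhere.
\item[(iii)] $\int_{\{\tau_w\geq5t\}}r_w^{-s}\tau_w^\beta\leq\delta\,\tau(X)^\beta$ and $\int_Qr_w^{-s}\tau_w^\beta\leq\tau(X)^\beta/\eta$.
\end{itemize}
\end{prop}

We first show that an edge of $\mathcal H$ can be approached at logarithmic cost.

\begin{lem}\label{lem:edge}
Let $\gamma,\delta\in(0,1)$, $X\in\mathcal H$, $g_2(X)\geq\gamma$ and $0<t\leq\gamma/4$. There is an $X$-construction $w$ in the frame $\diag(1/g_1(X),1)$ with
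\[
|(\nabla w-X)e_1|\leq\delta g_1(X),\qquad t\leq g_2(\nabla w)\leq(1+\delta)t,
\]
and content at most $C|\log t|^C$, where $C=C(\gamma,\delta)$.
\end{lem}

\begin{proof}
\emph{Step 1: One generation.} Let $Y\in\mathcal H$ satisfy $g_2(Y)>(1+\delta)t$ and $|(Y-X)e_1|\leq c\gamma$. Let $\lambda>0$ be small, $\Lambda=\diag(1/\lambda,1)$ and $N=\pm e_1\otimes e_2$. Then
\[
g_2(Y(\Id+rN))-t=|Ye_1|^2(r+r_-)(r_+-r)\qquad\text{with }r_\pm>0.
\]
The maximum of $g_2$ on this line is $l_2^2-d_0^2/|Ye_1|^2\geq\gamma/2$, so $\bar r=r_-+r_+$ is bounded above and below. Choose the sign of $N$ so that $\vartheta=r_-/\bar r\leq\frac12$.

Fix a small $\epsilon>0$, and let $\sigma_k=(1-\epsilon)^k$ and $n_0=\lceil1/\theta_0\rceil$. Stage $k=0,\dots,k_*-1$ consists of $n_0$ maps from Lemma \ref{lem:needle}. They have the shear $N$, amplitude $\lambda\epsilon\sigma_k\bar r$, fraction $\theta=\vartheta/n_0$, period $\rho$, and offsets $0,\theta\rho,\dots,(n_0-1)\theta\rho$. Number all these maps consecutively, and let $\Phi_i$ be associated with the set $\{x\in Q:\dist(x,Q^c)>iL\rho\}$. Put
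\[
w=Y\Lambda\circ\Phi_1\circ\Phi_2\circ\dots\circ\Phi_{n_0k_*}\circ\Lambda^{-1}.
\]

Consider a point for which the innermost set containing it belongs to stage $k$. All earlier maps act there as exact laminates, and their profiles add. Hence
\[
\nabla w=Y(\Id+rN)+E,\qquad|E|\leq C\epsilon\sigma_kr_-,\qquad|Ee_1|\leq C\lambda,
\]
where $-(1-\sigma_{k+1})r_-\leq r\leq(1-\sigma_k)r_++2\epsilon\sigma_k\bar r$. So $r$ is at distance at least $\sigma_kr_-/2$ from both roots. For small $\epsilon$ this gives $g_2(\nabla w)\geq t$.

Outside a boundary layer of width $Ck_*\rho$ in $Q$, we have $E=0$ and $r=\pm(1-\sigma_{k_*})r_\pm$. There $g_2(\nabla w)\leq(1+\delta)t$ for a suitable $k_*\leq C|\log t|$. By \eqref{eq:comp}, the mean of $(r_w^\Lambda)^{-s}$ is at most $Ck_*\rho^{-s}$, and the layer contributes at most $Ck_*^2\rho^{1-s}$ to it. We choose $\rho^{1-s}=c/k_*^2$, making this contribution at most $1/(4C_0)$.

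\emph{Step 2: Iteration.} Apply Lemma \ref{lem:iter} with $W=1$ and the frames $\diag(1/\lambda_k,1)$, where $\lambda_k=2^{-k}c(\gamma,\delta)g_1(X)$. A matrix is final once $g_2\leq(1+\delta)t$. Halving $\lambda$ costs a factor at most $2$, and the first column changes in total by at most $C\sum\lambda_k$. A bounded change of frame completes the proof.
\end{proof}

Applying the lemma twice, the second time with the indices exchanged, we obtain for $\tau(X)\geq\gamma$ and small $t$ an $X$-construction with
\begin{equation}\label{eq:twoedges}
\nabla w\ \text{ $\delta$-balanced},\qquad t/2\leq\tau_w\leq2t,\qquad\text{content at most }Ct^{-s}|\log t|^C.
\end{equation}
The factor $t^{-s}$ comes from the frame in the second application.

\begin{proof}[Proof of Proposition \ref{prop:planar}]
\emph{Step 1: Cascades near a well.} Let $X$ be balanced with $\tau=\tau(X)$ small, and let $c_X=Xe_1\cdot Xe_2$. Then $c_X^2=l_1^2l_2^2-d_0^2+O(\tau)$ is bounded below. Write $dg(N)$ for the derivative of $g=(g_1,g_2)$ along $X(\Id+rN)$ at $r=0$.

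We use two pairs of shears. The \emph{twin pair} is $-\sgn(c_X)\,e_2\otimes e_1$, $-\sgn(c_X)\,e_1\otimes e_2$. Each of these increases one $g_i$ and leaves the other exactly unchanged. Next, for $N=\sgn(c_X)(k,-1)\otimes(1,k)$ we have
\[
dg(N)=2\sgn(c_X)\big(c_X-k|Xe_1|^2,\ k(|Xe_2|^2-kc_X)\big).
\]
As $k$ runs from $0$ to $c_X/|Xe_1|^2$, this vector stays away from zero and takes all directions of the positive quadrant. The \emph{inner pair} consists of the shears with directions $(4,1)$ and $(1,4)$.

Let $4\leq R\leq M$, $t'\in[\tau/R,\tau/4]$, $J_0=2M^4$ and $t_j=\eta_jt'$. For either pair, the vectors $(1,1)$ and $g(X)-(t',t')$ are positive combinations of the two vectors $dg(N)$. Remove $g(X)-(t',t')$, to first order, by $M^4$ equal steps along each shear. Then remove $(t_j-t_{j+2})(1,1)$ in the steps $j+1,j+2$, for $j=J_0,J_0+2,\dots$. This defines $N_i$ and $\theta_i\leq C_M\tau$. For $\tau$ small depending on $M$, Proposition \ref{prop:cascade} applies and gives $|w-Xx|\leq C\tau$. On matrix pieces,
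\begin{equation}\label{eq:planarmatrix}
g_i(\nabla w)=t_j(1+O(1/M)),\qquad|\nabla w-X|\leq C\tau.
\end{equation}
If instead $\theta_i=0$ for $i>J_0$, then \eqref{eq:planarmatrix} holds with $t'$ in place of $t_j$. We call this the \emph{short cascade}.

All partial products in Proposition \ref{prop:cascade}(i) are within $C/M$ of $X$. So a factor $\Id+\mu N_i$ raises by at least $c\mu$ each $g_k$ with $dg_k(N_i)>0$.

\emph{Step 2: A contraction using the twin pair.} Take $R=4$ and $M$ large. Matrix pieces are $\delta$-balanced and contribute at most $C\tau^\beta/M$ to $\int r_w^{-s}\tau_w^\beta$.

Suppose that on $V$ only needles of type $e_1\otimes e_2$ occur. Then $g_1=t_j(1+O(1/M))$ and $g_2\geq c\mu$, and $V$ lies in a slab with normal $e_2+O(\tau)$. Insert Lemma \ref{lem:edge} with $t=g_1$ and a sufficiently small tolerance. By \eqref{eq:thin2}, these pieces have total content at most $C_M\tau^{1-s}|\log\tau|^{C_M}$. The other type is symmetric. If both types occur, insert \eqref{eq:twoedges} with $t=\tau/2$. By \eqref{eq:thin}, the total content is at most $C_M\tau^{2-2s}|\log\tau|^{C_M}$.

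Choosing first $M$ large and then $\tau\leq t_1$ small, we obtain an $X$-construction with $\delta$-balanced gradient and
\[
c_M\tau\leq\tau_w\leq\tau,\qquad\int_Qr_w^{-s}\tau_w^\beta\leq\frac{\tau^\beta}{2C_0}.
\]
Start with \eqref{eq:twoedges} at a small fixed level, and insert this construction finitely many times. It follows that for all $\gamma',\delta'>0$ there is $\eta'>0$ such that each $X$ with $\tau(X)\geq\gamma'$ has an $X$-construction with
\begin{equation}\label{eq:compact}
\nabla w\ \text{ $\delta$-balanced},\qquad\eta'\leq\tau_w\leq\delta,\qquad\int_Qr_w^{-s}\tau_w^\beta\leq\delta'.
\end{equation}

\emph{Step 3: Conclusion using the inner pair.} The contraction of Step 2 does not satisfy (ii) uniformly in $\tau$, so we now use the inner pair. Fix $M_1$ such that, with $t'=\tau/4$, the matrix pieces are $\delta$-balanced and contribute at most $\delta\tau^\beta/2$. On them $\tau_w\geq5\tau/R_1$ for some $R_1=R_1(M_1)\geq4$. We use this cascade if $\tau\geq R_1t$. If $4t\leq\tau<R_1t$, we use the short cascade with $t'=t$, and with $M_2\geq R_1$ so large that $|\log(g_i/t)|\leq\delta/2$ on matrix pieces. These then have bounded total content.

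In both cases $\tau_w$ is bounded below on the needle pieces by a constant depending only on $M_1,M_2$. By \eqref{eq:thin} their total content is at most $C\tau^{1-s}$. Insert \eqref{eq:compact} with $\delta'=1$ there. Since $1-s>\beta$, they contribute at most $\delta\tau^\beta/2$ if $\tau\leq t_2$, for a suitable $t_2\leq\delta$.

If $\tau(X)\geq\gamma':=\min\{\gamma,t_2\}$, use \eqref{eq:compact} directly with $\delta'=\delta\gamma'^\beta$. Choose $5t_*$ below the values of $\eta'$ which occurred. Then (i) and (iii) hold. Property (ii) follows from \eqref{eq:planarmatrix} on matrix pieces, and from $\tau_w\geq\eta'$ elsewhere.
\end{proof}

\section{The Geometry of a Twinning Triangle}\label{sec:geometry}

\subsection{Normal form}\label{sec:normal}

A linear change of the reference coordinates does not affect Theorem \ref{thm:threshold}(i), so we may take $v_k=e_k$. Let $\mathsf C_i$ be the value of $F^TF$ on the $i$-th well. The relations $\mathsf C_ie_k=\mathsf C_je_k$ give $\mathsf C_i=G+\kappa_ie_i\otimes e_i$. The numbers $G_{ii}$ and $(\cof G)_{ii}$ are principal minors of positive definite matrices, hence positive. Rescale the axes so that $(\cof G)_{ii}=1$. Then $\det\mathsf C_i=\det G+\kappa_i$, so $\kappa_i=\kappa\neq0$ for all $i$.

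Write $\Delta=\det G$ and $c_{ij}=(\cof G)_{ij}$. Keeping the letter $D$ for the determinant in the new coordinates, we have for distinct $i,j,k$
\begin{equation}\label{eq:identities}
\begin{gathered}
D^2=\Delta+\kappa,\qquad\Delta G_{kk}=1-c_{ij}^2,\qquad\Delta G_{jk}=c_{ij}c_{ik}-c_{jk},\\
G_{ik}+c_{ij}G_{jk}+c_{ik}G_{kk}=0.
\end{gathered}
\end{equation}
If $\Delta>0$, then $|c_{ij}|<1$; this is always the case when $\kappa<0$. If $\Delta\leq0$, then $|c_{ij}|\geq1$, and $\det\cof G\geq0$ forces $c_{12}c_{13}c_{23}>0$. In that case we reverse some axes so that all $c_{ij}\geq1$.

For $F\in\Sigma$ define
\[
S=\frac{F^TF-G}\kappa,\qquad\text{and, if }S>0,\qquad P=S^{-1},\qquad p_{ij}=-P_{ij}\quad(i\neq j).
\]
The three wells are $\{S=e_i\otimes e_i\}$; we denote their union by $K_\triangle$. Define the open intervals
\[
I_{ij}=\{a\in\R:\ G_{kk}+2(c_{ij}\pm1)a/\kappa>0\text{ for both signs}\}\ni0.
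\]
Set $a^*_{ij}=0$ if $\kappa>0$, and $a^*_{ij}=\kappa c_{ij}/\Delta$ if $\kappa<0$. All definitions and statements below are understood for every permutation of the indices.

\subsection{Shears at a well}

Near the first well we use the coordinates
\[
\Theta(F)=(y_2,y_3,z_2,z_3,q):=(S_{22},S_{33},S_{12},S_{13},S_{23}-S_{12}S_{13}).
\]
The entry $S_{11}$ is then fixed by the determinant. For $a\in\R$ let $w>0$ be the unique solution of
\begin{equation}\label{eq:aw}
a=\frac w2-\frac{D^2G_{33}}{2w}-c_{12},
\end{equation}
and set
\[
n=(w-c_{12},1,0),\qquad b=\frac\kappa{2w}\,Ge_3\times n,\qquad N_{12}(a)=b\otimes n.
\]
Let $\ell(E)=(\mathsf C_1E+E^T\mathsf C_1)_{23}=Ge_2\cdot Ee_3+Ge_3\cdot Ee_2$. After normalization to unit length, $N_{12}(a)$ and $N_{13}(a)$ are admissible for $\ell$, uniformly for bounded $a$. Indeed, \eqref{eq:potential} holds for a suitable multiple of
\[
\mathcal B\phi=Ge_3\times\nabla\p_2\phi+Ge_2\times\nabla\p_3\phi.
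\]

We compute the effect of replacing $F$ by $F(\Id+rN_{12}(a))$. From $G(Ge_3\times n)=e_3\times(\cof G)n$ and \eqref{eq:identities}, the matrix $\mathsf C_1b\otimes n+n\otimes\mathsf C_1b$ has the entries $\kappa$ and $\kappa a$ in the positions $22$ and $12$. Since $n\cdot e_3=b\cdot Ge_3=0$, the column $Se_3$ is replaced exactly by $Se_3+r(b\cdot Se_3)n$. Moreover $b_1=-\kappa G_{33}/(2w)$ and $b_3=-\frac\kappa2(G_{23}+c_{13}G_{33}/w)$.

Suppose that $|S-e_1\otimes e_1|\leq\epsilon$, $|r|\leq\epsilon$, $|z_3|\leq Cy_3$ and $|S_{23}|\leq C\epsilon y_3$. Then these formulas show that the increment of $\Theta$ is
\begin{equation}\label{eq:move}
r\,\Big(1+O(\epsilon),\ \ 0,\ \ a+O(\epsilon),\ \ O(y_3),\ \ y_3\big[\varphi_{12}(a,z_3/y_3)+O(\epsilon)\big]\Big),
\end{equation}
where
\[
\varphi_{12}(a,a')=-\frac\kappa2G_{23}-\frac{\kappa G_{33}}{2w}(c_{13}+a')-aa'.
\]

\begin{lem}\label{lem:algebra}
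We have $a^*_{ij}\in I_{ij}$, and the values $\varphi_{12}(a,a^*_{13})$, $a\in I_{12}$, lie in a compact subset of $I_{23}$. Furthermore, $\p_{a'}[\varphi_{12}(a,a')-\varphi_{13}(a',a)]$ never vanishes.
\end{lem}

\begin{proof}
If $\Delta\neq0$ and $\varphi=\frac\kappa{2\Delta}(c_{23}-\zeta)$, then
\[
G_{11}+2(c_{23}\pm1)\varphi/\kappa=(1\pm c_{23})(1\mp\zeta)/\Delta.
\]
So $\varphi\in I_{23}$ means $|\zeta|<1$ if $\Delta>0$, and $\zeta>1$ if $\Delta<0$. In particular $a^*_{23}\in I_{23}$.

In \eqref{eq:aw}, the value $w=1+c_{12}$ gives $a=-\kappa G_{33}/(2(1+c_{12}))$. Hence $a\in I_{12}$ implies $\kappa(w-1-c_{12})>0$. For $\Delta\neq0$, \eqref{eq:identities} and \eqref{eq:aw} give
\[
\varphi_{12}(a,a^*_{13})=\frac\kappa{2\Delta}(c_{23}-c_{13}\xi),\qquad\xi=\begin{cases}c_{12}+(1-c_{12}^2)/w&\text{if }\kappa>0,\\w-c_{12}&\text{if }\kappa<0.\end{cases}
\]
In the first case $\xi$ lies between $c_{12}$ and $1$, in the second between $-c_{12}$ and $1$. Thus $|c_{13}\xi|\leq|c_{13}|<1$ if $\Delta>0$, and $1<c_{13}\leq c_{13}\xi\leq c_{13}c_{12}$ if $\Delta<0$.

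If $\Delta=0$, then all $c_{ij}=1$, $w>2$ and $G(1,1,1)^T=0$. The value $\varphi=\varphi_{12}(a,0)$ is bounded, and
\[
G_{11}+4\varphi/\kappa=G_{22}+G_{33}(1-2/w)\geq G_{22}>0.
\]
The condition with the other sign is $G_{11}>0$.

Finally, let $w'$ correspond to $a'$ for the pair $13$. Then
\[
\varphi_{12}(a,a')-\varphi_{13}(a',a)=\frac\kappa4\Big(G_{22}\frac w{w'}-G_{33}\frac{w'}w\Big).
\]
Its derivative in $w'$ is nonzero, and $dw'/da'>0$.
\end{proof}

We now fix bounded open intervals
\[
I^0_{ij}\Subset I^1_{ij}\Subset I^2_{ij}\Subset I^3_{ij}\Subset I^4_{ij}\Subset I_{ij}
\]
and a number $\lambda_*\in(0,1)$. The interval $I^0_{23}$ contains $0$, $a^*_{23}$, $\varphi_{12}(I_{12},a^*_{13})$ and $\varphi_{13}(I_{13},a^*_{12})$. After choosing $I^1$ and $I^2$, we take $\lambda_*$ small and $I^3$ large, so that the numbers
\begin{equation}\label{eq:control}
a_\xi=\frac{\xi-\lambda_*a^*_{ij}}{1-\lambda_*},\qquad\xi\in I^2_{ij},
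\end{equation}
lie in a compact subset of $I^3_{ij}$.

\subsection{Planar leaves}\label{sec:leaves}

The reason for introducing $P$ is that fixing one of its columns leaves a planar two-well problem. A prime denotes the first two components of a vector, or the upper left block of a matrix. Let $F\in\Sigma$ with $S>0$, and put
\[
v=\frac{Pe_3}{P_{33}},\quad\omega=F^TFv=Gv+\frac\kappa{P_{33}}e_3,\quad\iota y=(y,0)-\frac{\omega'\cdot y}{\omega\cdot v}\,v,\quad\Gamma=G'-\frac{\omega'\otimes\omega'}{\omega\cdot v}.
\]
The map $\iota$ parametrizes $\omega^\perp$, and $\iota^TF^TF\iota=\Gamma+\kappa S'$. Taking determinants, we find that
\begin{equation}\label{eq:m}
m:=\Gamma_{22}S_{11}+\Gamma_{11}S_{22}-2\Gamma_{12}S_{12}+\kappa\det S'\quad\text{satisfies}\quad(\det\Gamma+\kappa m)\,\omega\cdot v=D^2.
\end{equation}
So $v,\omega,\iota,\Gamma,m$ depend only on $Pe_3$.

Assume that $\Gamma_{11},\Gamma_{22},m>0$. Let $f_{1,2}=(\sqrt{\Gamma_{22}},\pm\sqrt{\Gamma_{11}})$, and let $B$ have the columns $\iota f_1,\iota f_2,v$. Let $X$ be the positive square root of the Gram matrix of $F\iota f_1,F\iota f_2$. For $Z\in SL(2)$ define
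\[
F_Z=FB\diag(Z,1)B^{-1}.
\]
Then $F_Z^TF_Zv=\omega$, so $S(F_Z)v=e_3/P_{33}$ and the preceding identities hold for $F_Z$ too. If $S'(F_Z)>0$, it follows that $S(F_Z)>0$, with the same column $Pe_3$. Set $l_i^2=\Gamma f_i\cdot f_i+\kappa m$ and $d_0=\det X$. Since $|XZe_i|=|F_Z\iota f_i|$, \eqref{eq:m} gives, with $S=S(F_Z)$,
\begin{equation}\label{eq:leaf}
g_{1,2}(XZ)=\kappa^2\det S'-2\kappa\big(\Gamma_{12}\pm\sqrt{\Gamma_{11}\Gamma_{22}}\big)S_{12},\qquad l_1^2l_2^2-d_0^2=\kappa^2m^2.
\end{equation}
This computation is valid for any symmetric matrix in place of $G$.

As $P_{33}\to\infty$ with $p_{13},p_{23}$ bounded, $\Gamma_{11},\Gamma_{22},m$ tend to $1/G_{33}$, and $\Gamma_{12}$ tends to $-c_{12}/G_{33}$. The limit is the two-well problem of the first two wells. In it, for $\det S'>0$, the conditions $g_1,g_2>0$ say exactly that $S_{12}/\det S'\in I_{12}$. We also note that
\begin{equation}\label{eq:schur}
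\det S=\frac{\det S'}{P_{33}},\qquad\frac{S_{12}}{\det S'}=p_{12}+\frac{p_{13}p_{23}}{P_{33}},\qquad\begin{pmatrix}S_{13}\\S_{23}\end{pmatrix}=\frac{S'}{P_{33}}\begin{pmatrix}p_{13}\\p_{23}\end{pmatrix}.
\end{equation}
Finally, for bounded $S>0$ and small $\epsilon$, the cofactor formula yields
\begin{equation}\label{eq:stable}
|\tilde S-S|\leq\epsilon\det S\quad\Longrightarrow\quad\tilde S>0,\quad|\tilde P_{ij}-P_{ij}|\leq C\epsilon(1+|P_{ij}|).
\end{equation}

\begin{prop}[Moving along a leaf]\label{prop:leaf}
There is $\sigma_0>0$, depending only on the wells, such that for all $\gamma,\delta>0$ there are $C_*,t_*>0$ with the following property. Define $S$ and $P$ using a symmetric matrix $\hat G$ with $|\hat G-G|\leq\sigma_0$ in place of $G$. Let $F\in\Sigma$ satisfy
\[
S>0,\qquad p_{ij}\in I^4_{ij}\ \ (i\neq j),\qquad1/P_{33}\leq2\sigma_0,\qquad\det S'\geq\gamma.
\]
For $0<t\leq t_*$ there is an $F$-construction in the frame $\diag(1,1,P_{33}(F))$, of content at most $C_*t^{-\beta}$, whose gradients satisfy $S>0$ and, for $i=1,2$,
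\begin{equation}\label{eq:output}
|p_{i3}-p_{i3}(F)|+\Big|\log\frac{P_{33}}{P_{33}(F)}\Big|+\Big|\frac{S_{12}}{\det S'}-a^*_{12}\Big|+\Big|\log\frac{\det S'}t\Big|\leq\delta.
\end{equation}
Moreover $\max\{S_{11},S_{22}\}=1+O(t+1/P_{33}+|\hat G-G|)$, with a constant depending only on the wells.
\end{prop}

\begin{proof}
For small $\sigma_0$, all leaves considered are close to the limiting one. Rescale $f_1,f_2$ and $l_1,l_2$, by factors bounded above and below, so that $g_1=g_2=\det S'$ when $S_{12}=a^*_{12}\det S'$. By \eqref{eq:leaf}, the planar parameters lie in a compact set as in Section \ref{sec:planar}. By \eqref{eq:schur}, the planar matrix of $F$ satisfies $\tau\geq c\gamma$.

Let $\delta_1\ll\delta$. If $XZ$ is $\delta_1$-balanced with $\tau\leq\delta_1$, then \eqref{eq:leaf} gives
\[
\det S'=\tau(1+O(\delta_1)),\qquad S_{12}/\det S'=a^*_{12}+O(\delta_1)
\]
for $F_Z$. By \eqref{eq:m}, $\Gamma_{22}S_{11}+\Gamma_{11}S_{22}=m+O(\tau)$. So $S'>0$, and one of $S_{11},S_{22}$ is $O(\tau)$. The same identity shows that the last assertion follows from \eqref{eq:output}.

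\emph{Step 1: One generation.} Let $\tilde F$ be either $F$, or a matrix with $S>0$ on a nearby leaf whose planar matrix is balanced with $\tau\geq4t$. Denote its planar matrix by $X$. Take $w$ and $\eta$ from Proposition \ref{prop:planar}, with the parameters $c\gamma$ and $\delta_1$. Let $\Psi$ be obtained from $X^{-1}w$ by Lemma \ref{lem:cone}. For $0<\lambda\leq1/N$ put
\[
\Lambda=\Lambda(\tilde F,\lambda):=B(\tilde F)\diag(1,1,1/\lambda),\qquad u=\tilde F\Lambda\circ\Psi\circ\Lambda^{-1}.
\]

In the middle part $\nabla u=\tilde F_Z$, and outside the cones $\nabla u=\tilde F$. In the cones at the ends, Proposition \ref{prop:planar}(ii) and \eqref{eq:schur} give
\[
|\nabla u-\tilde F_Z|\leq CN\lambda\tau_w/\eta\leq C\epsilon\det S(\tilde F_Z),\qquad\epsilon:=N\lambda P_{33}/\eta.
\]
For small $\epsilon$, by \eqref{eq:stable}, the quantities $p_{i3}$, $\log P_{33}$, $S_{12}/\det S'$ and $\log\det S'$ at $\nabla u$ differ from those at $\tilde F_Z$ by $O(\epsilon)$. In particular, the axis $v$ changes by at most $CN\lambda/\eta$. Hence, in the ends,
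\[
|\Lambda(\tilde F,N\lambda)^{-1}\Lambda(\nabla u,\lambda/2)|\leq CN/\eta,
\]
while $\Lambda(\nabla u,\lambda/2)=\Lambda\diag(1,1,2)$ in the middle part.

Call a value of $\nabla u$ \emph{active} if it equals $\tilde F$ or comes from a point with $\tau_w\geq5t$. Active values are again of the type allowed for $\tilde F$. Let $W$ be $\tau^\beta$, evaluated at the planar matrix. Lemma \ref{lem:cone} and Proposition \ref{prop:planar}(iii) give
\[
\fint\mathbf 1_{\rm active}\big(r_u^{\Lambda(\nabla u,\lambda/2)}\big)^{-s}W(\nabla u)\leq C\big(\delta_1+\eta^{-1-s}N^{s-1}\big)W(\tilde F).
\]
Choose first $\delta_1$ small and then $N$ large, so that the factor is at most $1/(2C_0)$. The other values have $\tau$ close to $t$. They contribute at most $C(\gamma,\delta)\,t^{-\beta}W(\tilde F)$ to $\fint r_u^{-s}$.

\emph{Step 2: Iteration.} Apply Lemma \ref{lem:iter} with the frames $\Lambda(\cdot,\lambda_k)$, where $\lambda_k=2^{-k}c_1/P_{33}(F)$. The total change of $p_{i3}$ and $\log P_{33}$ is at most $CNc_1/\eta$. For small $c_1=c_1(\gamma,\delta)$ we thus stay on nearby leaves and obtain \eqref{eq:output}. Since $v=e_3+O(1/P_{33})$, passing from $\Lambda(F,\lambda_0)$ to $\diag(1,1,P_{33}(F))$ costs a factor $C(\gamma,\delta)$.
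\end{proof}

\section{Exact Solutions: Proof of Theorem \ref{thm:threshold}(i)}\label{sec:wells}

\subsection{States near the faces and near the wells}

For $\nu=1,2$ let
\[
\mathcal U_3^\nu=\{F\in\Sigma:\ S>0,\ 1/P_{33}<\sigma_0,\ p_{13}\in I^\nu_{13},\ p_{23}\in I^\nu_{23},\ p_{12}\in I^3_{12}\},
\]
and define $\mathcal U_1^\nu,\mathcal U_2^\nu$ by permutation. These sets are relatively open and independent of $s$.

The leading part of \eqref{eq:move} defines the \emph{model $12$-move} of length $r$ and control $a$,
\[
\Theta\mapsto\Theta+r\,\big(1,0,a,0,y_3\varphi_{12}(a,z_3/y_3)\big),
\]
and likewise the model $13$-move. A move is \emph{central} if its control is $a^*_{12}$, respectively $a^*_{13}$. The moves are compatible with the dilations $t\cdot\Theta=(ty_2,ty_3,tz_2,tz_3,t^2q)$. Let
\[
\Theta_*=(1,1,a^*_{12},a^*_{13},\varphi_*),\qquad\varphi_*=\tfrac12\big(\varphi_{12}(a^*_{12},a^*_{13})+\varphi_{13}(a^*_{13},a^*_{12})\big)\in I^0_{23}.
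\]
For $\xi\in I^2_{13}$, apply to $\lambda_*\cdot\Theta_*$ the central $12$-move of length $1-\lambda_*$. Then apply the $13$-move of the same length with the control $a_\xi$ from \eqref{eq:control}. The result has the form
\[
\Theta_\xi=(1,1,a^*_{12},\xi,q_\xi).
\]
We call $\Theta_*$ and the $\Theta_\xi$ \emph{reference states}. Let $\delta_0>0$ be a small constant, to be fixed in Proposition \ref{prop:vertex}. Define $\mathcal V(t)$ as the set of $F\in\Sigma$ such that, for some permutation of the indices, $t^{-1}\cdot\Theta(F)$ lies within $\delta_0$ of a reference state. For small $t$ we have $ct\leq\dist(F,K_\triangle)\leq Ct$ on $\mathcal V(t)$. Put $\mathcal V_{\leq t}=\bigcup_{0<t'\leq t}\mathcal V(t')$.

\begin{lem}\label{lem:faces}
Let $\gamma>0$ and let $t$ be small depending on $\gamma$. The following holds with $C=C(\gamma)$.
\begin{itemize}
\item[(i)] If $F\in\mathcal U_3^2$, $\det S'\geq\gamma$ and $1/P_{33}=t$, there is an $F$-construction in the frame $\diag(1,1,1/t)$ with gradient in $\mathcal V(t)$ and content at most $Ct^{-\beta}$.
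\item[(ii)] If $F\in\mathcal U_3^1$ and $\det S\geq\gamma$, there is an $F$-construction with gradient in $\mathcal V_{\leq t}$ and content at most $Ct^{-s-2\beta}$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\hat G$ be the symmetric matrix obtained from $G$ by adding $\kappa\alpha_1t^2$ to $G_{23}$ and $\kappa\alpha_2t^2$ to $G_{13}$, with bounded $\alpha_1,\alpha_2$. Since $\det S\geq\gamma t$, \eqref{eq:stable} shows that this changes $p_{ij}(F)$ and $\log P_{33}(F)$ by $O(t)$. Apply Proposition \ref{prop:leaf} with $\hat G$ at the level $t$, and then return to the coordinates defined by $G$.

Consider a gradient with $S_{11}=1+O(t)$. By \eqref{eq:schur} and \eqref{eq:output},
\[
t^{-1}\cdot\Theta=\big(1,1,a^*_{12},p_{13}(F),p_{23}(F)+\alpha_1\big)+O(\delta+t).
\]
With $\xi=p_{13}(F)$, $\alpha_1=q_\xi-p_{23}(F)$ and $\delta\ll\delta_0$, this gradient lies in $\mathcal V(t)$. The gradients with $S_{22}=1+O(t)$ are treated by the symmetric choice of $\alpha_2$.

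(ii) Here $\det S'$ and $1/P_{33}$ are at least $c\gamma$. Apply Proposition \ref{prop:leaf} with $\hat G=G$, a small $\delta$, and the level $t/10$. This gives content at most $Ct^{-\beta}$. By \eqref{eq:schur}, and after decreasing $\sigma_0$ if necessary, all gradients have $p_{ij}\in I^2_{ij}$.

Suppose, for instance, that $S_{11}$ is close to $1$. Then $P_{22}=S_{11}/\det S'+P_{23}^2/P_{33}$, so $ct\leq1/P_{22}\leq t$. The minor of $S$ complementary to $S_{22}$ equals $P_{22}\det S\geq c\gamma$. We may therefore insert (i),  with the indices $2$ and $3$ exchanged. Its frame costs $Ct^{-s}$ and its content is $Ct^{-\beta}$.
\end{proof}

\subsection{The contraction at a well}

\begin{prop}\label{prop:vertex}
There are $\delta_0,t_0>0$ such that for $t\leq t_0$ and $F\in\mathcal V(t)$ there is an $F$-construction $u$ with $\nabla u\in\mathcal V_{\leq t}$ and
\[
\int_Qr_u^{-s}\big(\dist^\beta(\nabla u,K_\triangle)+|\nabla u-F|\big)\leq\frac1{2C_0}\dist^\beta(F,K_\triangle).
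\]
\end{prop}

\begin{proof}
We choose $\delta_0$ small, then $M$ large, and then $t_0$ small. We may assume that the permutation in the definition of $\mathcal V(t)$ is the identity.

\emph{Step 1: Steering in the model.} Apply to $\Theta_*$ central moves of the types $13,12,13$ and lengths $-\frac14,-\frac12,-\frac14$. The coordinate $q$ decreases by $\frac38\varphi_{12}+\frac38\varphi_{13}=\frac34\varphi_*$, so the result is $\frac12\cdot\Theta_*$.

Now vary the three controls and the last two lengths. We claim that the derivative of the endpoint is invertible. The last two lengths and controls determine $(y_2,y_3,z_2,z_3)$ with invertible derivative. The remaining variation adds $e$ to the first control and $-e$ to the third. It fixes these four coordinates, and $z_3/y_3=a^*_{13}-e/3$ during the second move. The derivative of the final value of $q$ at $e=0$ is therefore
\[
\tfrac18\,\p_{a'}\big[\varphi_{12}(a^*_{12},a')-\varphi_{13}(a',a^*_{12})\big]\Big|_{a'=a^*_{13}},
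\]
which is nonzero by Lemma \ref{lem:algebra}. By the implicit function theorem, every state near $\Theta_*$ can be steered to every state near $\frac12\cdot\Theta_*$. The lengths and controls depend on both in a Lipschitz manner.

If the reference state of $F$ is $\Theta_\xi$, we first undo the two moves defining $\Theta_\xi$, at the scale $t$, and put $t'=\lambda_*t/2$. If it is $\Theta_*$, we put $t'=t/2$. Let $J_0=5M^4$ or $3M^4$, respectively, and $t_j=\eta_jt'$.

Define model states $\Theta_j$, $J_0\leq j\leq J$, backwards from $\Theta_J=t_J\cdot\Theta_*$. To pass from $\Theta_{j+2}$ to $\Theta_j$, use a central $12$-move and a central $13$-move, each of length $t_j-t_{j+2}$. These two moves increase $y_2y_3$ by amounts whose ratio is $1+O(M^{-4})$. Hence
\[
t_j^{-1}\cdot\Theta_j=\Theta_*+O(M^{-4}).
\]

Use the three moves above to reach $\Theta_{J_0}$ exactly. Split each of the three or five initial moves into $M^4$ equal steps, and continue through $\Theta_{J_0+1},\dots,\Theta_J$. This gives $J$ moves of negative length. Their controls are within $C(\delta_0+1/M)$ of the central ones, except possibly for the first $M^4$. Those are $13$-moves with control $a_\xi$.

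\emph{Step 2: The cascade.} Write the matrix of the $i$-th move as $\Id-\theta_i\mu N_i$, with an admissible shear $N_i$. Then $\theta_i\mu\leq CM^{-4}t_{\max\{i,J_0\}}$. Apply Proposition \ref{prop:cascade} with $F_0=F$. By \eqref{eq:move} with $\epsilon=C_Mt$, the states $\Theta(F_j)$ and $\Theta_j$ differ by at most $C_Mt^2$ in the first four coordinates, and by $C_Mt^3$ in the last. For small $t$ we conclude that
\[
t_j^{-1}\cdot\Theta(F_j)=\Theta_*+O(M^{-4}),\qquad J_0\leq j\leq J.
\]

\emph{Step 3: The gradients.} On a piece $V$, the gradient arises from $F_j$ by multiplying on the right by $T_j,T_{j-1},\dots,T_1$ in turn. All partial products are within $C/M$ of the first well. We follow the ratios
\[
\pi_{12}=z_2/y_2,\qquad\pi_{13}=z_3/y_3,\qquad\pi_{23}=q/(y_2y_3).
\]
The description below shows inductively that they remain bounded and that $y_2,y_3\geq t_j/2$. In particular $|S-e_1\otimes e_1|\leq C(y_2+y_3)$ throughout.

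The single factor $\Id+E_i$ satisfies
\[
|E_i|\leq CM^{-4}t_j,\qquad|\ell(E_i)|\leq C(\theta_i\mu)^2/\mu\leq Ct_j^2/M.
\]
It changes $S$ by $O(|E_i|)$, and $q$ by $\ell(E_i)/\kappa+O((y_2+y_3)|E_i|)$. Thus it changes $\log y_2$, $\log y_3$ and all three ratios by $O(1/M)$. This is the point at which admissibility of the shears is needed.

A factor $\Id+\mu N_i$ of type $12$ with control $a$ is described by \eqref{eq:move}, with $\epsilon=C/M$ and $r>0$ comparable to $\mu$. It fixes $y_3$, increases $y_2$ by at least $c\mu$, and changes $\pi_{13}$ by $O(\mu)$. It replaces $\pi_{12}$ by a convex combination of its old value and $a+O(1/M)$. It replaces $\pi_{23}$ by a convex combination of its old value and $\varphi_{12}(a,\pi_{13})+O(1/M)$. Type $13$ is symmetric. The changes of size $O(\mu)$ add up to $O(J\mu)=O(1/M)$.

Write $\approx$ for equality up to $C(\delta_0+1/M)$. Then $\pi_{12}\approx a^*_{12}$ throughout. The factors with control $a_\xi$ come last, so $\pi_{13}\approx a^*_{13}$ whenever a factor of type $12$ is applied. By the choice of $I^0_{23}$, the ratio $\pi_{23}$ therefore stays within $C(\delta_0+1/M)$ of $I^0_{23}$. Finally, for bounded ratios and small $y_2,y_3$, the cofactor formula gives
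\[
S>0,\qquad p_{ik}=\pi_{ik}+O(y_2+y_3),\qquad1/P_{kk}=y_k(1+O(y_2+y_3))\quad(k=2,3).
\]
For small $\delta_0$ and large $M$ we obtain the following alternatives.
\begin{itemize}
\item[(a)] On a matrix piece, $\nabla u\in\mathcal V(t_j)$ and $|\nabla u-F|\leq Ct$.
\item[(b)] If only needles of type $12$ occur, then $\nabla u\in\mathcal U_3^1$, $\det S'\geq c\mu$ and $c_Mt\leq1/P_{33}\leq t$. The symmetric statement holds if only type $13$ occurs.
\item[(c)] If both types occur, then $\nabla u\in\mathcal U_2^1$ and $\det S\geq c\mu^2$.
\end{itemize}

\emph{Step 4: Summation.} By Proposition \ref{prop:cascade}(iii), the pieces in (a) contribute at most $Ct^\beta/M+C_Mt$ to the integral in the statement.

On a piece in (b), say of type $12$, the normal in Proposition \ref{prop:cascade}(ii) has third component $O(t)$. Insert Lemma \ref{lem:faces}(i). By \eqref{eq:thin2}, the resulting total content is at most $C_Mt^{1-s}t^{-\beta}=C_Mt^{2\beta}$.

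A piece in (c) lies in two uniformly transversal slabs. Insert Lemma \ref{lem:faces}(ii). By \eqref{eq:thin}, the total content is at most $C_Mt^{2-s}t^{-s-2\beta}=C_Mt^{4\beta}$.

All gradients now lie in $\mathcal V_{\leq t}$, and the integral is at most $Ct^\beta/M+C_Mt^{2\beta}$. This proves the claim.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:threshold}(i)]
Let $\mathcal C_s(F)\in[0,\infty]$ be the infimum of the Gagliardo seminorm $[\nabla u-F]_{W^{s,1}(\R^3)}$ over all solutions of \eqref{eq:incl} on $Q$, extended by $Fx$. Let $\mathcal F$ be the set of $F\in\Sigma$ having a relative neighbourhood on which $\mathcal C_s$ is bounded for each $s\in(0,1)$.

If $w$ is an $F$-construction, then $\nabla w(x)=\nabla w(y)$ whenever $|x-y|<\max\{r_w(x),r_w(y)\}$. Integration in $x$ and $y$ gives
\begin{equation}\label{eq:gagliardo}
[\nabla w-F]_{W^{s,1}(\R^3)}\leq C\int_Qr_w^{-s}|\nabla w-F|.
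\end{equation}
The seminorm of a copy on a cube of side $h$ scales like $h^{3-s}$. Inserting solutions on Whitney cubes, we thus find
\begin{equation}\label{eq:cost}
\mathcal C_s(F)\leq C\int_Qr_w^{-s}\big(|\nabla w-F|+\mathcal C_s(\nabla w)\big).
\end{equation}

\emph{Step 1: $\mathcal U^1_k\subset\mathcal F$.} Let $F\in\mathcal V_{\leq t_0}$. Starting from $u_0=Fx$, obtain $u_{k+1}$ by inserting Proposition \ref{prop:vertex} on all components of $\mathcal R(u_k)$. By \eqref{eq:insert} and \eqref{eq:gagliardo},
\[
\int_Qr_{u_k}^{-s}\dist^\beta(\nabla u_k,K_\triangle)+[\nabla u_{k+1}-\nabla u_k]_{W^{s,1}(\R^3)}\leq C2^{-k}.
\]
The gradients are uniformly bounded and equal $F$ outside $Q$. They therefore converge in $W^{s,1}(Q)$, and the limit is the gradient of a solution. So $\mathcal C_s$ is bounded on $\mathcal V_{\leq t_0}$. By Lemma \ref{lem:faces}(ii) and \eqref{eq:cost}, it is locally bounded on $\mathcal U^1_k$. As this open set does not depend on $s$, it is contained in $\mathcal F$.

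\emph{Step 2: $\mathcal F$ is lamination convex.} Let $F$ lie strictly between two rank-one connected elements of $\mathcal F$. They have the form $F(\Id\pm r_\pm b\otimes n)$, with $r_\pm>0$ and $b,n$ orthonormal. Use orthonormal coordinates in which $b=e_1$ and $n=e_2$. Apply Lemma \ref{lem:edge} with
\[
X=\Id+\tfrac12(r_--r_+)\,e_1\otimes e_2,\qquad d_0=1,\qquad l_1=2,\qquad l_2^2=1+\tfrac14(r_-+r_+)^2,
\]
and with $\delta,t$ small. After multiplication by $X^{-1}$, we get a planar $\Id$-construction of finite content, with gradient arbitrarily close to $\{\Id\pm r_\pm e_1\otimes e_2\}$.

Apply Lemma \ref{lem:cone}, conjugate by $\Lambda=\diag(1,1,1/\lambda)$ with $\lambda\ll1/N$, and multiply by $F$. The gradient is now either arbitrarily close to one of the two endpoints or equal to $F$. The latter part contributes $O(N^{s-1})$ to the mean of $(r^\Lambda)^{-s}$. For large $N$, Lemma \ref{lem:iter} removes it, and a change of frame gives an $F$-construction $w$ of finite content. Now \eqref{eq:cost}, applied to $\tilde FF^{-1}w$, bounds $\mathcal C_s(\tilde F)$ for $\tilde F$ in a neighbourhood of $F$ which does not depend on $s$.

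\emph{Step 3: $\mathcal T\subset\mathcal F$.} Let $S=\diag(\sigma_1,\sigma_2,\sigma_3)>0$. Then $\sigma_3<1$. For $\kappa>0$ this follows by expanding the determinant, and for $\kappa<0$ by comparison with $\mathsf C_3$. In Section \ref{sec:leaves} we now have $v=e_3$ and
\[
\Gamma_{ii}=\frac{1+\kappa\sigma_3G_{ii}}{G_{33}+\kappa\sigma_3}>0,\qquad m=\frac{1-\sigma_3}{G_{33}+\kappa\sigma_3}>0,\qquad g_1=g_2=\kappa^2\sigma_1\sigma_2>0.
\]
Here we used that $1+\kappa G_{ii}$, $i=1,2$, is a principal minor of $\mathsf C_3$. Split $X$ along $X(\Id+re_1\otimes e_2)$, and then split both endpoints along $e_2\otimes e_1$. This exhibits $F$ as a second order laminate of matrices $F_Z$ with $g_1=g_2=t$, for any small $t>0$. By \eqref{eq:leaf} and \eqref{eq:m}, each $S(F_Z)$ is diagonal and positive, with one entry $O(t)$. So $F_Z\in\mathcal U^1_1\cup\mathcal U^1_2$, and $F\in\mathcal F$.

\emph{Step 4: General domains and exponents.} Let $F\in\mathcal F$ and $sp<1$. On a bounded Lipschitz domain, $\int_\Omega\dist(x,\p\Omega)^{-sp}<\infty$. Placing solutions on its Whitney cubes gives a solution with $\nabla u-F\in W^{sp,1}(\R^3)$. Finally, $[f]^p_{W^{s,p}}\leq(2\|f\|_\infty)^{p-1}[f]_{W^{sp,1}}$.
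\end{proof}

\section{Energy Bounds and Sharpness: Proofs of Theorems \ref{thm:threshold}(ii) and \ref{thm:energy}}\label{sec:energy}

\subsection{Upper bound}

Let $u$ be a solution with $w=u-Fx$ and $\nabla w\in W^{s,1}(\R^3)$, as constructed above. Let $w_\epsilon$ be the mollification of $w$ at the scale $\epsilon$. Then
\[
\|\nabla w_\epsilon\|_\infty\leq C,\qquad\|\nabla w_\epsilon-\nabla w\|_{L^1}+\epsilon\|\nabla^2w_\epsilon\|_{L^1}\leq C\epsilon^s.
\]
Cut $w_\epsilon$ off smoothly in a boundary layer of width $\epsilon$. There $|w_\epsilon|\leq C\epsilon$, so the result has bounded gradient and Hessian $O(1/\epsilon)$. The layer costs $C\epsilon$. Elsewhere $\dist^p(F+\nabla w_\epsilon,K)\leq C|\nabla w_\epsilon-\nabla w|$. This proves the upper bound in Theorem \ref{thm:energy}.

\subsection{Lower bounds}

Choose coordinates in which the normal in (N) is $\pm e_3$ and, near that point, $\Omega=\{x_3>f(x')\}$. By compactness of $K$,
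\begin{equation}\label{eq:incompatible}
|(A-F)e_1|+|(A-F)e_2|\geq c_0>0\qquad\text{for all }A\in K.
\end{equation}
For a square $q$ of side $Lh$ in a small patch, let
\[
B=\{x'\in q,\ h<x_3-f<2h\},\qquad B^+=\{x'\in q,\ 0<x_3-f<2h\}.
\]
Let $u=Fx+w$ with $w\in W^{1,1}_0(\Omega)$. Let $\bar A$ be the average of $\nabla u$ over $B$, weighted with a standard bump function of $x'\in q$. The boundary condition gives $\fint_B|w|\leq Ch\fint_{B^+}|\nabla w|$. Integrating by parts along the level sets of $x_3-f$, we obtain for $i=1,2$
\[
|(\bar A-F)e_i|\leq C\big(L^{-1}+\|\nabla f\|_\infty\big)\fint_{B^+}\big(1+\dist(\nabla u,K)\big).
\]
Fix $L$ large and the patch small. Then \eqref{eq:incompatible} yields
\begin{equation}\label{eq:box}
c\leq\fint_B\fint_B|\nabla u(x)-\nabla u(y)|+\fint_{B^+}\dist(\nabla u,K).
\end{equation}
For each small dyadic $h$ there are at least $ch^{-2}$ such boxes over disjoint squares. The boxes $B$ for different values of $h$ are disjoint.

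If $u$ solves \eqref{eq:incl}, then \eqref{eq:box} and Jensen's inequality give
\[
[\nabla u]^p_{W^{s,p}(\Omega)}\geq c\sum_hh^{-2}h^{3-sp}.
\]
The sum diverges for $sp\geq1$, which proves Theorem \ref{thm:threshold}(ii).

Now let $u$ have energy $E\leq\epsilon^{1/2}$. Sum \eqref{eq:box} over one layer of boxes, using the Poincar\'e and H\"older inequalities. This gives
\[
c\leq|D^2u|(\text{layer})+(E/h)^{1/p}.
\]
So every layer with $h\geq C\epsilon^{1/2}$ carries a fixed amount of $|D^2u|$. There are at least $c|\log\epsilon|$ of them, and hence $E\geq c\,\epsilon|\log\epsilon|$. This completes the proof of Theorem \ref{thm:energy}. \qed

\section{Cubic Austenite: Proof of Theorem \ref{thm:cubic}}\label{sec:cubic}

\emph{Step 1: Finding a triangle.} In case (a) the three variants form a twinning triangle with $v_k=e_k$.

Otherwise, we look for an orthonormal basis of two-fold axes of the cube in which all off-diagonal entries of $\mathsf C$ are nonzero. In case (b) the standard basis works. In the basis $e_i,(e_j\pm e_k)/\sqrt2$, the product of the off-diagonal entries is
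\[
\tfrac14(\mathsf C_{ij}^2-\mathsf C_{ik}^2)(\mathsf C_{jj}-\mathsf C_{kk}).
\]
If (c) holds but (b) fails, we may assume $\mathsf C_{23}=0\neq\mathsf C_{12}$. Suppose that all three products vanish. The choice $i=2$ gives $\mathsf C_{11}=\mathsf C_{33}$. Then $i=3$, if $\mathsf C_{13}\neq0$, or $i=1$, if $\mathsf C_{13}=0$, shows that the diagonal is constant. This contradicts (c).

In such a basis, $\mathsf C=G+\kappa\,n\otimes n$ with $G$ diagonal, $\kappa=\pm1$ and all components of $n$ nonzero. The half-turns $R_i\in\mathcal P$ about the basis vectors give $R_i\mathsf CR_i^T=G+\kappa R_in\otimes R_in$. The vectors $R_in$ are linearly independent, so these wells form a twinning triangle, with $v_k$ the dual basis.

\emph{Step 2: Symmetrization.} We use the classical argument based on Mallard's law, cf.~\cite{Bha92,DK03}. The set $\mathcal F$ is nonempty, lamination convex, and invariant under $F\mapsto OFR$ for $O\in SO(3)$ and $R\in\mathcal P$.

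Let $F\in\mathcal F$ and let $e$ be a coordinate vector. Choose $b\perp e$ such that $F'=F(\Id+b\otimes e)$ has $e$ as an eigenvector of $F'^TF'$. The half-turn about $e$ maps the Cauchy--Green tensor of $F=F'(\Id-b\otimes e)$ to that of $F'(\Id+b\otimes e)$. Both matrices thus lie in $\mathcal F$, and so does their midpoint $F'$. Using $e_3$ and then $e_2$, we find a positive diagonal matrix $\diag(\alpha_1,\alpha_2,\alpha_3)\in\mathcal F$.

Exchanging $\alpha_1$ and $\alpha_2$ preserves $\mathcal F$. In the basis $e_1\pm e_2$, these two matrices generate the wells of Section \ref{sec:planar} with $l_1^2=l_2^2=\alpha_1^2+\alpha_2^2$. The two splittings used above therefore show that $\diag(\alpha_1',\alpha_2',\alpha_3)\in\mathcal F$ whenever $\alpha_1'\alpha_2'=\alpha_1\alpha_2$ and $\alpha_1'$ lies between $\alpha_1$ and $\alpha_2$. Apply this to the largest and the smallest entry to make one entry equal to $D^{1/3}$, and then to the remaining two. We obtain $D^{1/3}\Id\in\mathcal F$. As $\mathcal F$ is relatively open, the proof is complete. \qed

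\end{document}
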